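\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{parskip}
\usepackage{enumitem}
\usepackage[colorlinks]{hyperref}
\setlist[enumerate]{leftmargin=2em,itemsep=3pt,topsep=5pt,label=\textup{(\roman*)}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\Q}{\operatorname Q}
\newcommand{\Homeo}{\operatorname{Homeo}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\N}{\mathcal N}
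\newcommand{\LL}{\mathcal L}

\begin{document}
\title[Extension of Gambaudo--Ghys quasimorphisms]
{Extension of Gambaudo--Ghys quasimorphisms to area-preserving
homeomorphisms of the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Gambaudo--Ghys quasimorphism on the group of
compactly supported area-preserving diffeomorphisms of the disc extends
to a homogeneous quasimorphism on the corresponding group of
homeomorphisms. In particular, the signature quasimorphisms extend.
The case of two strands is the known extension of the Calabi
homomorphism. No nonzero Gambaudo--Ghys quasimorphism of the disc is
$C^0$-continuous. We show that each of them is, up to a multiple of the
Calabi homomorphism, a pointwise limit of $C^0$-continuous
quasimorphisms with uniformly bounded defects. As an application, the
radial twists, including the infinite ones, do not normally generate the
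group of area-preserving homeomorphisms.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:introduction}

Much of the algebra of groups of area-preserving maps is governed by
real-valued invariants that are additive up to a bounded error. The
oldest is the Calabi homomorphism, which measures the average linking
of two trajectories \cite{GG1997}. Gambaudo and Ghys \cite{GG2004}
replaced the linking number by a quasimorphism on a braid group, such
as the signature, and obtained an infinite-dimensional space of
quasimorphisms. Fathi \cite{Fathi} asked whether the Calabi
homomorphism extends to area-preserving homeomorphisms; see also
\cite{Ghys}. The same question arises for every Gambaudo--Ghys
quasimorphism. A homeomorphism still traces braids, but their
complexity need not be integrable near the diagonals, so the defining
integral has no meaning.

Two kinds of extension theorems are known. Cristofaro-Gardiner,
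Humili\`ere, Mak, Seyfaddini and Smith \cite{CHMSS2} extended the
Calabi homomorphism, using their Floer-theoretic link invariants
\cite{CHMSS1}. On closed orientable surfaces of positive genus,
Brandenbursky, K\k edra, Marcinkowski and Shelukhin \cite{BKMS}
obtained continuous extensions for quasimorphisms that vanish on the
braids supported in a disc. Brandenbursky \cite{Brandenbursky} did the
same on nonorientable surfaces. On the disc itself, only the zero
quasimorphism satisfies that vanishing condition. Here we solve the
extension problem on the disc for all quasimorphisms and all numbers of
strands.

Let $\D\subset\R^2$ be an open round disc of area one, and let $\mu$ be
its area measure. We write $\Diff_c(\D,\mu)$ and $\Homeo_c(\D,\mu)$ for
the groups of compactly supported area-preserving diffeomorphisms and
homeomorphisms. The pure braid group on $n$ strands is $P_n$, and
$\Q(K)$ is the space of homogeneous quasimorphisms on a group $K$.

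\emph{Extension.}
The Gambaudo--Ghys construction, recalled in
Section~\ref{sec:preliminaries}, is a linear map
$$
\G_n:\Q(P_n)\longrightarrow\Q(\Diff_c(\D,\mu)).
$$

\begin{theorem}\label{thm:extension}
For every $n\ge2$ and every $q\in\Q(P_n)$, the quasimorphism $\G_n(q)$
is the restriction of a homogeneous quasimorphism on
$\Homeo_c(\D,\mu)$.
\end{theorem}

The theorem applies to the signature quasimorphisms of \cite{GG2004}
and to those defined by the $\omega$-signatures of \cite{GG2005}.
It follows that a diffeomorphism with zero Calabi invariant on which
some $\G_n(q)$ is nonzero has positive stable commutator length even
when commutators of homeomorphisms are allowed.

The case $n=2$ is the theorem of \cite{CHMSS2}, which we quote and do
not reprove. To our knowledge, no extension was known for any
$\G_n(q)$ other than the multiples of the Calabi homomorphism. A nonzero
$\G_n(q)$ is never $C^0$-continuous (Remark~\ref{rem:scaling}), and as
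in \cite{CHMSS2} our extensions use the axiom of choice.

\emph{Approximation by continuous quasimorphisms.}
Call $q\in\Q(P_n)$ \emph{primitive} if it vanishes on every braid
supported in a disc that misses at least one of the $n$ points. By
Lemma~\ref{lem:primitive}, every Gambaudo--Ghys quasimorphism is a
finite sum of those given by primitive quasimorphisms. The main step is
the following statement.

\begin{theorem}\label{thm:approximation}
Let $n\ge3$ and let $q\in\Q(P_n)$ be primitive. There are
$C^0$-continuous homogeneous quasimorphisms $\varphi_\delta$ on
$\Homeo_c(\D,\mu)$, for $0<\delta\le\frac14$, with the following
properties.
\begin{enumerate}
\item Their defects are bounded independently of $\delta$.
\item Each $\varphi_\delta$ vanishes on the diffeomorphisms supported
in a disc of area less than $\delta$.
\item For every $f\in\Diff_c(\D,\mu)$, we have
$\lim_{\delta\to0}\varphi_\delta(f)=\G_n(q)(f)$.
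\end{enumerate}
\end{theorem}

Continuous quasimorphisms were constructed on the disc by
Entov--Polterovich--Py \cite{EPP}, and on the sphere in \cite{CHMSS1}
and by Jia--Webb \cite{JiaWebb}. The point of
Theorem~\ref{thm:approximation} is that the limit is prescribed while
the defects stay bounded.

\emph{A normal subgroup.}
A \emph{radial twist} is a homeomorphism
$(\varrho,\vartheta)\mapsto(\varrho,\vartheta+\tau(\varrho))$ in polar
coordinates, where $\tau$ is continuous for $\varrho>0$ and vanishes
near the boundary. The function $\tau$ may grow arbitrarily fast at the
center. Cristofaro-Gardiner, Humili\`ere and Seyfaddini \cite{CHS}
proved that $\Homeo_c(\D,\mu)$ is not simple by exhibiting a normal
subgroup that omits some radial twists. We find a proper normal
subgroup that contains all of them.

\begin{theorem}\label{thm:twists}
The normal closure of the radial twists is a proper subgroup of
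$\Homeo_c(\D,\mu)$.
\end{theorem}

The proofs of Theorems~\ref{thm:approximation} and~\ref{thm:twists} use
no Floer theory.

\emph{The method.}
We start from the idea behind the extension theorems of
\cite{BKMS,Brandenbursky}: a braid quasimorphism that vanishes on disc
braids does not see what a map does at small scales. We create this
vanishing by adding strands. Keep $n-1$ of the points, and average over
the last one by adding $N$ random points. These points measure area,
and we can ask for a quasimorphism on the larger braid group that
vanishes on the discs containing at most $\delta N$ of them. We
construct one whose defect is independent of $N$ and $\delta$, and
which nearly agrees with the averaged $q$ on the braids of any fixed
diffeomorphism.

The construction has two parts. The value of $q$ on the full twist is
matched by a rotation number of a Burau--Gassner representation, in
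which the added points have very small weights. The use of such
representations to produce quasimorphisms goes back to \cite{GG2005}.
What remains is Lipschitz on a hyperbolic graph, where the small discs
can be coned off. Approximating a surface by many punctures is an idea
of Bowden--Hensel--Webb \cite{BHW}, and a hyperbolic graph defined by
an area condition appears in \cite{JiaWebb}.

Section~\ref{sec:preliminaries} contains the conventions and the
reduction to primitive quasimorphisms. Section~\ref{sec:graph}
introduces the hyperbolic graph, and Section~\ref{sec:truncation} shows
how to carry a quasimorphism over to the coned-off graph.
Section~\ref{sec:rotation} constructs the rotation numbers. The three
theorems are proved in Section~\ref{sec:proofs}.

\section[Preliminaries]{Preliminaries: quasimorphisms, braid groups,
trajectories and continuity}\label{sec:preliminaries}

\emph{Quasimorphisms.}
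The defect of $q:K\to\R$ is $D(q)=\sup_{g,h}|q(gh)-q(g)-q(h)|$. If it
is finite, the homogenization $g\mapsto\lim q(g^k)/k$ is within $D(q)$
of $q$. A homogeneous quasimorphism is constant on conjugacy classes,
restricts to a homomorphism on each abelian subgroup, and vanishes on
each subgroup on which it is bounded; see \cite{Calegari}.

\emph{Braid groups.}
We regard $P_k$ as the group of isotopy classes of compactly supported
homeomorphisms of $\R^2$ fixing each point of a base configuration
$z^0=(z^0_1,\ldots,z^0_k)$. Let $\Delta$ be a closed disc whose
boundary misses $z^0$. We write $P_\Delta$ for the subgroup of classes
supported in $\Delta$, and $T_\Delta$ for the Dehn twist about
$\partial\Delta$. Discs containing the same base points give conjugate
subgroups and conjugate twists. The group $P_\Delta$ is generated by
twists about discs containing two points. Choosing one such twist for
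each pair of points gives a basis of the abelianization of $P_k$, dual
to the linking numbers $\lk$. The full twist, given by a disc
containing all the points, is central. See \cite{FarbMargalit} for
these facts and for the change of coordinates principle.

\emph{The trajectory cocycle.}
Take base points with distinct horizontal coordinates, with $z_1^0$
lower than $\D$ and lower than the other base points. For almost every
$z\in\D^k$, join $z^0$ to $z$ as follows. First move all points except
the first one linearly. Then move the first point horizontally, and
finally move it vertically. Let $h_z$ be the endpoint of a compactly
supported ambient isotopy that realizes this motion, and put
$$
\gamma(f,z)=[h_{fz}^{-1}\circ f\circ h_z]\in P_k.
$$
Then $\gamma(fg,z)=\gamma(f,gz)\gamma(g,z)$.

Denote by $a(z)$ the vertical half-line going down from $z_1$, and put
$a_0=a(z^0)$. No point crosses the half-line below the first point
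during the motion. Hence, up to isotopy,
\begin{equation}\label{eq:rays}
h_{fz}\text{ carries the pair }\bigl(a_0,\gamma(f,z)a_0\bigr)
\text{ to }\bigl(a(fz),f(a(z))\bigr).
\end{equation}

Say that two strands cross when their horizontal coordinates agree. Two
strands cross at most twice along a closing path. If $f$ is $C^1$-close
to the identity, they cross at most once along the isotopy
$(1-t)\id+tf$. Every $f\in\Diff_c(\D,\mu)$ is a product of such elements
of $\Diff_c(\D,\mu)$. Thus any two strands of $\gamma(f,z)$ cross at
most $C(f)$ times, independently of $k$ and $z$.

In particular, for $q\in\Q(P_k)$ the integrand in
$$
\Psi_q(f)=\int_{\D^k}q(\gamma(f,z))\,d\mu^k(z)
$$
is bounded. The function $\Psi_q$ has defect at most $D(q)$, and
$\G_k(q)$ is its homogenization. Other base points, or other closing
paths with boundedly many crossings, change the integrand by an amount
bounded independently of $f$. So this is the quasimorphism of
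\cite{GG2004}. The linking number on $P_2$ gives a nonzero multiple of
the Calabi homomorphism \cite{GG1997}.

The next lemma is the form in which we use the vanishing condition of
\cite{BKMS,Brandenbursky}.

\begin{lemma}\label{lem:local}
Let $U\subset\D$ be a smoothly embedded disc and let $q\in\Q(P_k)$. Let
$\mathcal I$ be a family of subsets of $\{1,\ldots,k\}$ such that $q$
vanishes on $P_\Delta$ whenever $\{i:z^0_i\in\Delta\}\in\mathcal I$.
Put $E=\{z\in\D^k:\{i:z_i\in U\}\in\mathcal I\}$. Then every
$f\in\Diff_c(\D,\mu)$ supported in $U$ satisfies
$$
\Bigl|\int_Eq(\gamma(f,z))\,d\mu^k(z)\Bigr|\le2D(q).
$$
\end{lemma}

\begin{proof}
The set $E$ is invariant under $f$. For $z\in E$, choose measurably a
second closing path in three stages. It goes from $z^0$ to a fixed
configuration having the same set of points in $U$. It then moves the
outside points in the complement of $U$, in a way that depends only on
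their targets. Finally it moves the inside points in $U$. The first two
stages are the same for $z$ and $fz$. With these paths the trajectory
braid is therefore conjugate to a braid supported in $U$, on which $q$
vanishes.

Let $u(z)$ be the value of $q$ on the difference of the two closing
paths. We obtain
$$
|q(\gamma(f,z))-u(z)+u(fz)|\le2D(q).
$$
Hence $u\circ f-u$ is integrable on $E$. Its integral is zero: this is
clear for the bounded functions $\max(-M,\min(u,M))$, and dominated
convergence applies as $M\to\infty$.
\end{proof}

\begin{lemma}\label{lem:primitive}
For every $q\in\Q(P_n)$, the quasimorphism $\G_n(q)$ is a finite sum of
terms $\G_k(q')$, with $2\le k\le n$ and $q'\in\Q(P_k)$ primitive.
\end{lemma}

\begin{proof}
For $I\subset\{1,\ldots,n\}$, let $p_I:P_n\to P_I$ forget the strands
outside $I$. Let $s_I$ be its section onto $P_\Delta$, for a disc
$\Delta$ containing exactly the points of $I$. The operators
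$E_Iq=q\circ s_I\circ p_I$ do not depend on the discs, by conjugation
invariance, and they satisfy $E_IE_J=E_{I\cap J}$. Put
$$
q_I=\sum_{J\subset I}(-1)^{|I\setminus J|}E_Jq .
$$
Then $q=\sum_Iq_I$. We have $E_Iq_I=q_I$, and $E_Jq_I=0$ for
$J\subsetneq I$. So $q_I=q'_I\circ p_I$ with $q_I'\in\Q(P_I)$
primitive, and $\G_n(q_I)=\G_{|I|}(q'_I)$. The terms with $|I|\le1$ are
zero.
\end{proof}

\emph{Continuity.}
We use the following result of Entov, Polterovich and Py
\cite[Theorem~1.7 and Proposition~1.4]{EPP}, together with the
$C^0$-density of $\Diff_c(\D,\mu)$ in $\Homeo_c(\D,\mu)$ \cite{Oh}.

\begin{proposition}\label{prop:EPP}
A homogeneous quasimorphism on $\Diff_c(\D,\mu)$ is $C^0$-continuous if
and only if, for some $\delta>0$, it vanishes on all elements supported
in a disc of area less than $\delta$. In that case it extends to a
continuous homogeneous quasimorphism on $\Homeo_c(\D,\mu)$ with the
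same defect.
\end{proposition}

\begin{remark}\label{rem:scaling}
Let $f_U$ be a rescaled copy of $f\in\Diff_c(\D,\mu)$ in a round disc
$U\subset\D$. If $q\in\Q(P_n)$ is primitive, then by
Lemma~\ref{lem:local} only the configurations inside $U$ contribute
after homogenization. Therefore
\begin{equation}\label{eq:scaling}
\G_n(q)(f_U)=\mu(U)^n\,\G_n(q)(f).
\end{equation}
For arbitrary $q$, the value $\G_n(q)(f_U)$ is thus a polynomial in
$\mu(U)$ whose value at one is $\G_n(q)(f)$. By
Proposition~\ref{prop:EPP}, a nonzero $\G_n(q)$ is not
$C^0$-continuous.
\end{remark}

\emph{Notation for the rest of the paper.}
Fix $m\ge2$, $N\ge3$ and $0<\delta\le\frac14$, and put $P=P_{m+N}$. The
first $m$ base points form the set $X=\{x_1,\ldots,x_m\}$, and the
remaining $N$ form the set $Y$. The half-line $a_0$ ends at $x_1$.

\section{A hyperbolic graph of rays}\label{sec:graph}

We work on the sphere $S^2=\R^2\cup\{\infty\}$ with marked points
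$X\cup Y\cup\{\infty\}$. A \emph{ray} is a simple arc from $\infty$ to
a point of $X$ whose interior contains no marked point. A \emph{spine}
is a simple arc that contains $X$, has its ends in $X$, and misses
$Y\cup\{\infty\}$. A ray \emph{avoids} a spine if it meets it only at
its own endpoint. Two arcs are called disjoint if they meet at most at
their ends.

The vertices of the graph $\A$ are the isotopy classes of rays. Two of
them are adjacent if they have representatives that avoid a common
spine. Let $d$ be the distance in $\A$.

Disjoint rays are adjacent. If their endpoints differ, their union does
not separate the sphere. If their endpoints agree, the spine can pass
from one side of their union to the other through that endpoint.

Call a disc $\Delta\subset\R^2$ \emph{small} if it contains $X$ and at
most $\delta N$ points of $Y$. Let $\C(\Delta)$ be the set of rays that
cross $\partial\Delta$ exactly once. The graph $\A_\delta$ is obtained
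from $\A$ by joining any two elements of $\C(\Delta)$ by a \emph{new
edge}, for every small disc $\Delta$. The group $P$ acts on both
graphs. In this section, \emph{bounded} means bounded by a universal
constant.

Let $K\subset S^2\setminus Y$ be a finite connected graph containing
$\infty$. Call it \emph{essential} if it meets $X$ or separates two
points of $X$. A graph disjoint from $X$ is essential exactly when it
carries a cycle that is nonzero in $H_1(S^2\setminus X)$. For essential
$K$, let $\N(K)$ be the set of rays that avoid some spine meeting $K$
in at most six points. This set may be empty. If $K\subset K'$, then
$\N(K')\subset\N(K)$.

\begin{lemma}\label{lem:bounded-set}
Let $K$ be essential. Then $\N(K)$ has diameter at most $15$ in $\A$.
If $\sigma$ is an arc from $x_2$ to $Y$ with
$\sigma\cap K=\emptyset$, then each element of $\N(K)$ is within
distance $7$ of a ray disjoint from $\sigma$.
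\end{lemma}

\begin{proof}
First, a ray $c$ that crosses a spine $S$ at most $k$ times is within
distance $k$ of a ray avoiding $S$. To see this, choose a crossing $p$
and a point $x\in X$ such that the subarc of $S$ between them contains
no other crossing and no other point of $X$. Follow $c$ from $\infty$
to $p$, and then follow $S$ to $x$. After a small push, the new ray is
disjoint from $c$ and crosses $S$ fewer times.

Let $S$ and $S'$ be spines meeting $K$ in at most six points. If $K$
meets $X$, it contains a ray. This ray is disjoint from $\sigma$ and
crosses each spine at most six times, which proves both assertions.

Otherwise, let $W$ and $W'$ be distinct components of $S^2\setminus K$
that meet $X$. The spine $S$ has a subarc from a point of $X\cap W$ to
$K$ with interior in $W\setminus X$. The spine $S'$ has such a subarc
in $W'$. Continue both subarcs to $\infty$ inside one tree in $K$. The
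resulting rays $c$ and $c'$ can be pushed apart. Moreover, $c$ crosses
$S$ at most six times, and $c'$ crosses $S'$ at most six times. This
gives the bound $1+6+1+6+1$. For the second assertion, choose $W$ not
containing $\sigma$ and use $c$.
\end{proof}

We say that two rays $a,b$ ending at $x_1$ form a \emph{thick pair} if
more than $\delta N$ points of $Y$ can be joined to $x_2$ by arcs that
miss $a\cup b$.

\begin{proposition}\label{prop:hyperbolic}
There are universal constants $k_0$ and $r_0$ with the following
properties.
\begin{enumerate}
\item The graphs $\A$ and $\A_\delta$ are connected and
$k_0$-hyperbolic.
\item Let $a,b$ be a thick pair and let $I$ be a geodesic from $a$ to
$b$ in $\A$. The nearest-point projections to $I$ of the two ends of
any new edge are at distance at most $r_0$ in $\A$.
\end{enumerate}
\end{proposition}

\begin{proof}
We apply Bowditch's criterion \cite[Proposition~3.1]{Bowditch}. Suppose
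that each pair of vertices $a,b$ lies in a connected subgraph
$\LL(a,b)$, that $\LL(a,b)$ has diameter at most $h$ for adjacent
$a,b$, and that $\LL(a,b)$ always lies in the $h$-neighborhood of
$\LL(a,c)\cup\LL(c,b)$. Then the graph is hyperbolic, and $\LL(a,b)$ is
at finite Hausdorff distance from each geodesic joining $a$ to $b$,
with constants depending only on $h$. Our subgraphs are a variant of
the unicorn and bicorn paths of \cite{HPW,Rasmussen}.

Fix a complete hyperbolic metric of finite area on the punctured
sphere. Represent rays by geodesics, parametrized by $[0,1]$ starting
at $\infty$. We use repeatedly that passing to geodesic representatives
does not increase the number of crossings of two arcs or curves.

We begin with an observation. Let $K$ be an essential union of initial
segments of at most three rays. Suppose that it becomes inessential
when each segment is shortened by an arbitrarily small amount. Then
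\begin{equation}\label{eq:nonempty}
\N(K)\ne\emptyset .
\end{equation}
Indeed, $X$ lies in one complementary disc of the shortened graph.
Within that disc we can choose a spine that meets each of the three
removed short arcs at most twice.

\emph{The subgraphs.}
For distinct rays $a,b$, put $K_{s,t}=a[0,s]\cup b[0,t]$, and let
$\LL(a,b)$ be the union of the sets $\N(K_{s,t})$ over all essential
$K_{s,t}$. Put $\LL(a,a)=\{a\}$. The parameters of the essential graphs
form a finite union of quadrants $\{s\ge s_i,\ t\ge t_i\}$ in the unit
square. List the minimal parameters as
$$
(1,0)=(s_0,t_0),\ \ldots,\ (s_l,t_l)=(0,1),
$$
with $s_i$ decreasing and $t_i$ increasing. Then $\LL(a,b)$ is the
union of the sets $\N(K_{s_i,t_i})$, and it contains $a$ and $b$.
Consecutive sets both contain $\N(K_{s_i,t_{i+1}})$, which is nonempty
by \eqref{eq:nonempty}. By Lemma~\ref{lem:bounded-set}, adding paths of
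length at most $15$ turns $\LL(a,b)$ into a connected subgraph. We
ignore these paths, since they only change the constants.

\emph{Triangles.}
Let $c$ be a third ray and let $K=K_{s_i,t_i}$. Shorten both segments
of $K$ to obtain an inessential graph $K^\circ$. Remove so little that
the interiors of the removed arcs contain no intersection points of the
three rays. Let $u$ be the first time at which $K^\circ\cup c[0,u]$ is
essential. By \eqref{eq:nonempty}, the graph $K^+=K\cup c[0,u]$ has
$\N(K^+)\ne\emptyset$.

If $u=1$, put $K'=c$. Otherwise $c(u)$ lies on $K^\circ$, say
$c(u)=a(s)$, and we put $K'=a[0,s]\cup c[0,u]$. Every cycle of
$K^\circ\cup c[0,u]$ is the sum of a multiple of the loop
$a[0,s]-c[0,u]$ and a cycle carried by an inessential graph. Hence this
loop is nonzero in $H_1(S^2\setminus X)$, and $K'$ is essential.

In both cases $\N(K^+)\subset\N(K)\cap\N(K')$. So $\N(K)$ meets
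$\LL(a,c)\cup\LL(c,b)$, and it lies in the $15$-neighborhood of that
union.

\emph{Edges.}
If $a$ and $b$ avoid a common spine, that spine meets every $K_{s,t}$
in at most two points. All the sets $\N(K_{s,t})$ then contain $a$, so
$\LL(a,b)$ is bounded.

Now let $a,b\in\C(\Delta)$, with $\partial\Delta$ geodesic, and let $K$
and $K^\circ$ be as above. We claim that $X$ lies in one component of
$\Delta\setminus K^\circ$. If not, then since $K^\circ$ is inessential,
it contains a cross-cut of $\Delta$ separating two points of $X$. This
cross-cut joins the points where $a$ and $b$ enter $\Delta$. Together
with the parts of $a$ and $b$ outside $\Delta$, it gives a nonzero
cycle in $K^\circ$, a contradiction.

The spine in \eqref{eq:nonempty} can therefore be chosen inside
$\Delta$, and some element of $\C(\Delta)$ avoids it. Thus
\begin{equation}\label{eq:convex}
\LL(a,b)\text{ lies within distance $15$ of }\C(\Delta)\text{ in }\A .
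\end{equation}
In particular, $\LL(a,b)$ is bounded in $\A_\delta$. The criterion now
proves~(i) for both graphs.

\emph{Projections.}
Fix a small disc $\Delta$ with geodesic boundary. Let $\sigma$ be a
simple geodesic arc that starts in $X$ and meets $\partial\Delta$.
Follow it until it first meets $\partial\Delta$, and continue outside
$\Delta$ to $\infty$. Call the resulting ray $\pi_\Delta(\sigma)$. If
$\sigma$ and $\sigma'$ are equal or disjoint, then any choices of
$\pi_\Delta(\sigma)$ and $\pi_\Delta(\sigma')$ avoid a common spine in
$\Delta$, so they are at distance at most one.

The map $\pi_\Delta$ is $2$-Lipschitz on $\A$. Indeed, let $c,c'$ avoid
a spine $S$ made of geodesic arcs. If $S\subset\Delta$, both
projections avoid $S$. Otherwise one of the arcs $\sigma$ of $S$ meets
$\partial\Delta$, and both projections are within distance one of
$\pi_\Delta(\sigma)$. Also, $\pi_\Delta$ moves each element of
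$\C(\Delta)$ by at most one.

Let $a,b$ be a thick pair. There is a geodesic arc $\sigma$ from $x_2$
to a point of $Y\setminus\Delta$ that misses $a\cup b$. By
Lemma~\ref{lem:bounded-set}, each element of $\LL(a,b)$ is within
distance $7$ of a ray disjoint from $\sigma$. Hence
$\pi_\Delta(\LL(a,b))$ is bounded, and so is $\pi_\Delta(I)$.

Finally, let $c,c'\in\C(\Delta)$ have nearest points $w,w'$ on $I$. By
hyperbolicity, either $d(w,w')$ is bounded, or $w$ and $w'$ are at
bounded distance from a geodesic joining $c$ to $c'$. In the second
case they are at bounded distance from $\C(\Delta)$, by
\eqref{eq:convex}. Then $\pi_\Delta$ moves them a bounded distance, and
their images lie in the bounded set $\pi_\Delta(I)$. This proves~(ii).
\end{proof}

\section{Truncation of quasimorphisms}\label{sec:truncation}

We now turn a quasimorphism that is Lipschitz on $\A$ into one that is
Lipschitz on $\A_\delta$. As in the counting construction of
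Epstein--Fujiwara \cite{EpsteinFujiwara}, we minimize a perturbed
length and antisymmetrize. Our perturbation is the given quasimorphism
itself, which lets us recover its values. Let $d_\delta$ be the
distance in $\A_\delta$.

\begin{proposition}\label{prop:truncation}
Let $\psi\in\Q(P)$ satisfy $D(\psi)\le M$ and
$|\psi(g)|\le M(1+d(a_0,ga_0))$ for all $g\in P$. There are
$\psi_\delta\in\Q(P)$ and a constant $C$, depending only on $M$, such
that:
\begin{enumerate}
\item $D(\psi_\delta)\le C$, and
$|\psi_\delta(g)|\le C(1+d_\delta(a_0,ga_0))$ for all $g\in P$;
\item $|\psi_\delta(g)-\psi(g)|\le C$ whenever $a_0,ga_0$ is a thick
pair.
\end{enumerate}
\end{proposition}

\begin{proof}
All constants in this proof depend only on $M$. The orbit of $a_0$
consists of the rays ending at $x_1$, and every vertex is within
distance one of it. Define a $P$-invariant function on pairs of
vertices by
$$
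\psi(u,v)=\sup\{\psi(g^{-1}h):d(ga_0,u)\le1,\ d(ha_0,v)\le1\}.
$$
Two admissible choices of $g$ differ by an element on which
$|\psi|\le3M$. So there is a constant $c$ that bounds each of
$$
|\psi(u,v)+\psi(v,w)-\psi(u,w)|,\quad|\psi(u,v)+\psi(v,u)|,\quad
|\psi(a_0,ga_0)-\psi(g)|,
$$
and for which $|\psi(u,v)|\le Md(u,v)+c$. Put
$$
\rho(u,v)=(M+1)d(u,v)+\psi(u,v)+c .
$$
Then $\rho\ge d$, and $\rho$ satisfies the triangle inequality. If $v$
lies on a geodesic of $\A$ from $u$ to $w$, then
\begin{equation}\label{eq:split}
\rho(u,v)+\rho(v,w)\le\rho(u,w)+2c .
\end{equation}

Let $\pi$ be a nearest-point projection to a geodesic of $\A$. We claim
that
\begin{equation}\label{eq:project}
\rho(\pi u,\pi v)\le\rho(u,v)+c_1
\end{equation}
for a constant $c_1$. This is clear if $d(\pi u,\pi v)$ is below a
threshold depending on $k_0$. Above that threshold, hyperbolicity gives
$$
d(u,v)\ge d(u,\pi u)+d(\pi u,\pi v)+d(\pi v,v)-O(1).
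$$
We also have
$\psi(u,v)\ge\psi(\pi u,\pi v)-Md(u,\pi u)-Md(\pi v,v)-O(1)$, and the
two inequalities imply \eqref{eq:project}. Let $c_2$ be an upper bound
for $\rho$ on pairs at distance at most $r_0$, and put $L=2c_1+c_2+1$.

A \emph{chain} is a sequence of steps of two kinds. An ordinary step
goes from any vertex $u$ to any vertex $v$ and costs $\rho(u,v)$. A
step along a new edge costs $L$. Let $\nu(u,v)$ be the infimum of the
costs of chains from $u$ to $v$ with at least one step. The function
$\nu$ is invariant, satisfies the triangle inequality, and obeys
$$
d_\delta\le\nu\le c_3(d_\delta+1).
$$

Take a chain from $u$ to $v$ of cost at most $\nu(u,v)+1$. Replacing
each ordinary step by a geodesic of $\A$ gives a path in $\A_\delta$.
Let $p,p'$ be vertices of this path, in this order. By
\eqref{eq:split}, subdividing the chain at $p$ and $p'$ adds at most
$4c$ to its cost. Near-minimality then shows that the portion from $p$
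to $p'$ costs at most $\nu(p,p')+4c+1$. The number of edges in that
portion is at most its cost. So the path is a uniform quasigeodesic in
$\A_\delta$.

Every vertex $p$ of the path satisfies
$\nu(u,p)+\nu(p,v)\le\nu(u,v)+2c+1$. By the Morse lemma,
$$
\nu(u,v)=\nu(u,w)+\nu(w,v)+O(1)
$$
whenever $w$ is at bounded distance from a geodesic of $\A_\delta$
joining $u$ to $v$. Apply this to a center $w$ of a triangle, for all
three sides and in both directions. It shows that
$\beta(u,v)=\frac12(\nu(u,v)-\nu(v,u))$ satisfies
$$
\beta(u_1,u_2)+\beta(u_2,u_3)+\beta(u_3,u_1)=O(1).
$$
Hence $g\mapsto\beta(a_0,ga_0)$ is a quasimorphism. Its homogenization
$\psi_\delta$ satisfies~(i).

For~(ii), let $u,v$ be a thick pair, and let $\pi$ be the projection to
a geodesic of $\A$ joining them. Consider a chain from $u$ to $v$ with
$k\ge1$ new edges. After merging consecutive ordinary steps, it has at
most $k+1$ ordinary steps. Project its vertices by $\pi$. The triangle
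inequality, \eqref{eq:project} and
Proposition~\ref{prop:hyperbolic}(ii) give
$$
\rho(u,v)\le(\text{cost of the chain})-kL+(k+1)c_1+kc_2
\le(\text{cost of the chain}).
$$
Thus $\nu(u,v)=\rho(u,v)$, and in the same way $\nu(v,u)=\rho(v,u)$.
Consequently $\beta(u,v)=\psi(u,v)+O(1)$, which proves~(ii).
\end{proof}

\section{Rotation numbers of Burau--Gassner representations}
\label{sec:rotation}

Put $\lambda=1/(2m)$. For $0\le\eta\le\lambda/2$, give the marked
points the weights
$$
\theta(x_2)=\frac1m-\eta,\qquad\theta(x_i)=\frac1m\ \ (i\ne2),\qquad
\theta(y)=\frac\lambda N\ \ (y\in Y),
$$
and $\theta(\infty)=1-\lambda+\eta$. The weights lie in $(0,1)$ and
their sum is two. The weight $\theta(\Delta)$ of a disc is the sum of
the weights in it. A disc in $\R^2$ that misses a point of $X$ has
weight less than one. Fix a disc $\Delta_0$ that contains $X$, misses
$Y$, and whose boundary is crossed once by $a_0$. Let $H_0\subset P$ be
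the stabilizer of the isotopy class of $\partial\Delta_0$.

In this section rays are smooth arcs that end at $x_1$ and that, near
infinity, are straight and point into the lower half-plane.

\begin{proposition}\label{prop:rotation}
There are $R_\eta\in\Q(P)$, of defect at most one, with the following
properties.
\begin{enumerate}
\item If $\theta(\Delta)<1$, then $R_\eta$ vanishes on $P_\Delta$.
\item On $H_0$ we have $R_0=\frac\lambda N\sum_{y\in Y}\lk(x_1,y)$.
\item Let $g\in P$. After a compactly supported change of coordinates,
represent $a_0$ and $ga_0$ by rays $a$ and $b$. Let $c$ be a ray that
crosses each of them finitely many times and transversally, and that is
tangent to neither at $x_1$. Then
$$
|R_\eta(g)-R_0(g)|\le1+C\eta .
$$
The constant $C$ depends only on $m$, the arcs $a,b,c$ and the position
of $x_2$. In particular, it does not depend on $Y$ or $N$. If $c$ is
disjoint from $a$ and from $b$, it depends only on $m$.
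\end{enumerate}
\end{proposition}

\begin{proof}
We use the following facts from Deligne--Mostow
\cite[Section~2, in particular Corollary~2.21]{DM}. Consider a sphere
with at least three punctures, carrying weights $\theta(p)\in(0,1)$
with integer sum $k$. Take the unitary local system of rank one with
monodromy $e^{2\pi i\theta(p)}$ about $p$. Its first homology agrees
with its locally finite first homology and, by duality, with its first
cohomology. A simple arc joining two different punctures defines a
nonzero class. A fixed imaginary multiple of the intersection pairing
is a nondegenerate Hermitian form $\langle\cdot,\cdot\rangle$ with
positive index $k-1$. For $k=2$, the class of the form
$\omega=\prod_{p\ne\infty}(\zeta-p)^{-\theta(p)}d\zeta$ is positive.

Let $V_\eta$ be this Hermitian space for our weights. It has positive
index one and varies continuously with $\eta$. Trivialize the local
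system over a distant lower half-plane. Compactly supported
homeomorphisms then give a linear isometric action of $P$ on $V_\eta$.

Let $V_\Delta$ be the subspace carried by a disc $\Delta$ containing at
least two marked points. Apply the facts above to the sphere obtained by
collapsing the complement of $\Delta$ to a puncture. If
$\theta(\Delta)<1$, then $V_\Delta$ is negative definite. If
$1<\theta(\Delta)<2$, it is nondegenerate of positive index one. For
$\Delta\subset\R^2$, the twist $T_\Delta$ acts on $V_\Delta$ by the
scalar $e^{2\pi i\epsilon\theta(\Delta)}$, where the sign
$\epsilon=\pm1$ depends only on the conventions. For $g\in P_\Delta$
and every $v$ we have $gv-v\in V_\Delta$. So if $\theta(\Delta)<1$, the
group $P_\Delta$ acts trivially on $V_\Delta^\perp$ and fixes a
positive vector.

\emph{Definition of $R_\eta$.}
Positive vectors $u,v,w$ satisfy
\begin{equation}\label{eq:cartan}
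|\langle u,v\rangle|^2\ge\langle u,u\rangle\langle v,v\rangle,\qquad
\operatorname{Re}\bigl(\langle u,v\rangle\langle v,w\rangle
\langle w,u\rangle\bigr)>0 .
\end{equation}
To check the second inequality, normalize $u=(1,0)$, $v=(1,v')$ and
$w=(1,w')$, with $|v'|,|w'|<1$. The product is then
$1-v'\cdot\overline{w'}$. The same computation applies when $w$ is a
nonzero null vector.

The set $\Omega_\eta$ of positive vectors is homotopy equivalent to a
circle. On its universal cover $\widetilde\Omega_\eta$, let
$\angle(\tilde u,\tilde v)$ be the continuous branch of
$\frac1{2\pi}\arg\langle u,v\rangle$ that vanishes on the diagonal. By
\eqref{eq:cartan},
\begin{equation}\label{eq:angle}
|\angle(\tilde u,\tilde v)+\angle(\tilde v,\tilde w)
-\angle(\tilde u,\tilde w)|\le\tfrac14 .
\end{equation}

Let the finite punctures vary, and normalize the branch of $\omega$ by
its asymptotics in the lower half-plane. The class of $\omega$ gives a
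$P$-equivariant map from the universal cover of the configuration space
to $\Omega_0$. This map lifts to $\widetilde\Omega_0$, and therefore so
does the action of $P$. By the covering homotopy property we obtain
lifted actions on all the $\widetilde\Omega_\eta$, continuous in
$\eta$. Put
$$
R_\eta(g)=\lim_{k\to\infty}\frac{\angle(g^k\tilde v,\tilde v)}k .
$$
By \eqref{eq:angle}, this is a homogeneous quasimorphism of defect at
most one that does not depend on $\tilde v$, and
\begin{equation}\label{eq:close}
|R_\eta(g)-\angle(g\tilde v,\tilde v)|\le\tfrac14 .
\end{equation}
Applying \eqref{eq:close} to $g^k$ shows that $R_\eta(g)$ is continuous
in $\eta$.

A subgroup that fixes a positive vector acts by translations on the
fiber over it. So $R_\eta$ restricts to an integer-valued homomorphism
on that subgroup. If $\Delta$ contains exactly two points and $\eta>0$,
then $\theta(\Delta)<1$. Hence $R_\eta(T_\Delta)$ is an integer, and by
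continuity it is the same for all $\eta\ge0$. These twists give a basis
of the abelianization of $P$. After changing the lifts by a
homomorphism $P\to\Z$, we may therefore assume that $R_\eta$ vanishes
on all of them. Finally, replace $R_\eta$ by $\epsilon R_\eta$ and
$\angle$ by $\epsilon\angle$.

\emph{Proof of} (i).
On $P_\Delta$, the function $R_\eta$ is a homomorphism that vanishes on
a generating set.

\emph{Proof of} (ii).
For $\eta=0$, the disc $\Delta_0$ has weight one, so
$\partial\Delta_0$ defines a class $e\in V_0$. This class is null. It
is nonzero because $\partial\Delta_0$ crosses $a_0$ once. The group
$H_0$ preserves the line through $e$. Hence each element of $H_0$
changes a continuous branch of
$\frac\epsilon{2\pi}\arg\langle\cdot,e\rangle$ on $\widetilde\Omega_0$
by a constant. These constants define a homomorphism, which by
\eqref{eq:cartan} with $w=e$ is at bounded distance from $R_0$. So
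$R_0$ is a homomorphism on $H_0$.

The group $H_0$ is generated by twists $T_\Delta$ of three types. The
disc $\Delta$ contains two points of $X$, or two points of $Y$, or $X$
and one point of $Y$. Both sides of~(ii) vanish on the first two types.
For the third type, $\theta(\Delta)=1+\lambda/N-\eta$. Thus
$R_\eta(T_\Delta)=0$ for $\eta>\lambda/N$. For $\eta<\lambda/N$, the
space $V_\Delta$ contains a positive vector, and
$R_\eta(T_\Delta)\equiv\lambda/N-\eta$ modulo $\Z$. Continuity gives
$R_0(T_\Delta)=\lambda/N$, as required.

\emph{Proof of} (iii).
A ray $a$ defines a class $v_\eta(a)$, continuous in $\eta$, and
$v_\eta(ga)=gv_\eta(a)$. A thin disc around $a$ in $S^2$ has weight
$\theta(x_1)+\theta(\infty)\in(1,2)$. It carries a one-dimensional
space, which is therefore positive. So $v_\eta(a)$ is a positive
vector. Its norm is the same for all rays and depends only on
$\theta(x_1)$ and $\theta(\infty)$. By \eqref{eq:cartan}, the modulus
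of $\langle v_\eta(a),v_\eta(c)\rangle$ has a positive lower bound
depending only on $m$.

Represent $v_\eta(a)$ by a compact cycle. It consists of a compact part
of $a$, a very small circle around $x_1$, and a very large circle. The
circles have coefficients of the form
$\pm(1-e^{\pm2\pi i\theta(p)})^{-1}$, with $p=x_1$ and $p=\infty$, and
each of them meets $c$ once. If $a$ and $c$ cross $k$ times, the
pairing is a sum of $k+2$ terms. Up to a fixed factor, each term is the
product of one of these coefficients, or a sign, with a holonomy
$$
\exp\Bigl(2\pi i\sum_{p\in X\cup Y}w_p\,\theta(p)\Bigr).
$$
Here the $w_p$ are the winding numbers of the loop that comes from the
lower half-plane along the cycle and returns along $c$.

Only $\theta(x_2)$ and $\theta(\infty)$ depend on $\eta$. The numbers
$k$ and $w_{x_2}$ do not depend on $Y$, and they are universally
bounded when $a$ and $c$ are disjoint. Hence the argument of
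$\langle v_\eta(a),v_\eta(c)\rangle$ is Lipschitz in $\eta$, with a
constant of the kind asserted. The same holds with $b$ in place of $a$.

Choose lifts $\tilde v_\eta$ of $v_\eta(a)$ and $\tilde w_\eta$ of
$v_\eta(c)$ that are continuous in $\eta$. By \eqref{eq:angle} and
\eqref{eq:close}, the number $R_\eta(g)$ is within $\frac12$ of
$$
\angle(g\tilde v_\eta,\tilde w_\eta)+\angle(\tilde w_\eta,\tilde v_\eta).
$$
We have just shown that this sum is Lipschitz in $\eta$, which
proves~(iii).
\end{proof}

\section{Proofs of Theorems~\ref{thm:extension},
\ref{thm:approximation} and~\ref{thm:twists}}\label{sec:proofs}

Let $n=m+1\ge3$, and let $q\in\Q(P_n)$ be primitive. Let $\kappa$ be
its value on the full twist. For $y\in Y$, let $p_y:P\to P_n$ forget
all strands outside $X\cup\{y\}$. Define elements of $\Q(P)$ by
$$
q_N=\frac1N\sum_{y\in Y}q\circ p_y,\qquad
\psi=q_N-\frac\kappa\lambda R_0 .
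$$
From now on, $C$ denotes a constant depending only on $q$, and $C(f)$ a
constant depending only on $q$ and $f$. Neither depends on $N$ or
$\delta$.

\begin{lemma}\label{lem:lipschitz}
We have $D(\psi)\le C$ and $|\psi(g)|\le C(1+d(a_0,ga_0))$ for all
$g\in P$.
\end{lemma}

\begin{proof}
The defect is at most $D(q)+|\kappa|/\lambda$.

If $g\in H_0$, then $p_y(g)$ is the product of a braid supported in
$\Delta_0$ and the full twist raised to the power $\lk(x_1,y)(g)$.
Since $q$ is primitive, $q(p_y(g))=\kappa\lk(x_1,y)(g)$. By
Proposition~\ref{prop:rotation}(ii), the quasimorphism $\psi$ vanishes
on $H_0$. In particular, it vanishes on the full twist of $P$.

For $1\le i\le m$, fix a ray $a_i$ ending at $x_i$ and crossing
$\partial\Delta_0$ once, with $a_1=a_0$. Its stabilizer $H_i$ is
generated by the full twist and by $P_\Delta$, where $\Delta$ contains
every point of $X\cup Y$ except $x_i$. On $P_\Delta$, the function
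$q_N$ vanishes by primitivity, and $R_0$ vanishes by
Proposition~\ref{prop:rotation}(i). So $\psi$ vanishes on $H_i$.

Consider pairs consisting of a disc that contains $X$ and misses $Y$,
and a ray that crosses its boundary once. By the change of coordinates
principle, each such pair is a $P$-translate of some $(\Delta_0,a_i)$.
An edge of $\A$ gives two such pairs with the same disc, namely a thin
neighborhood of the spine. A path of length $k$ from $a_0$ to $ga_0$
therefore expresses $g$ as a product of at most $2k+1$ elements of
$H_0\cup H_1\cup\dots\cup H_m$. Hence $|\psi(g)|\le2kD(\psi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:approximation}]
Apply Proposition~\ref{prop:truncation} to $\psi$. Put
$\eta=2\lambda\delta$ and
$$
q_{\delta,N}=\psi_\delta+\frac\kappa\lambda R_\eta\in\Q(P).
$$
Then $D(q_{\delta,N})\le C$. We claim that
\begin{equation}\label{eq:vanishing}
q_{\delta,N}\text{ vanishes on }P_\Delta\text{ whenever }
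|\Delta\cap Y|\le\delta N .
\end{equation}
If $\Delta$ misses a point of $X$, then $\theta(\Delta)<1$ and
$P_\Delta$ fixes a ray. Otherwise $\Delta$ is small. In that case
$\theta(\Delta)\le1-\eta+\lambda\delta<1$, and $P_\Delta$ preserves
$\C(\Delta)$, which has diameter one in $\A_\delta$. In both cases
$R_\eta$ vanishes on $P_\Delta$. Also $\psi_\delta$ is bounded on
$P_\Delta$, and hence zero there. This proves \eqref{eq:vanishing}.

\emph{Comparison with $q$.}
Let $f\in\Diff_c(\D,\mu)$. For $z\in\D^{m+N}$, write
$\gamma=\gamma(f,z)$ and
$$
e(z)=q_{\delta,N}(\gamma)-q_N(\gamma)
=(\psi_\delta-\psi)(\gamma)+\frac\kappa\lambda(R_\eta-R_0)(\gamma).
$$
We estimate $e$ in the coordinates of \eqref{eq:rays}. The marked
points are then $fz$, and the two rays are $a=a(fz)$ and $b=f(a(z))$.
These rays depend only on $f$ and $z_1$.

Suppose first that $f$ is $C^1$-close to the identity. Then $a$ is
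vertical and $b$ is nearly vertical. So a slanted half-line $c$ from
$f(z_1)$ is disjoint from both, and $d(a,b)\le2$.
Lemma~\ref{lem:lipschitz} and Propositions~\ref{prop:truncation}(i)
and~\ref{prop:rotation}(iii) give $|e(z)|\le C$. For arbitrary $f$, the
cocycle identity and the bounds on the defects now give
\begin{equation}\label{eq:domination}
|e(z)|\le C(f),\qquad|q_{\delta,N}(\gamma(f,z))|\le C(f)
\end{equation}
for almost every $z$. The second inequality also uses the bound on
crossings from Section~\ref{sec:preliminaries}, which controls $q_N$.

Next, fix the first $m$ coordinates of $z$ in general position. Choose
a smooth ray $c$ as in Proposition~\ref{prop:rotation}(iii). It almost
surely misses the other $N$ points. So
$|R_\eta(\gamma)-R_0(\gamma)|\le2$ almost surely, for all $N$, once
$\delta$ is small enough.

Choose also a round disc $B\subset\D$ around $f(z_2)$ that misses
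$a\cup b$. The last $N$ coordinates of $fz$ are independent and have
law $\mu$. If $\delta<\mu(B)$, then with probability tending to one as
$N\to\infty$, more than $\delta N$ of them lie in $B$. In that event
$a,b$ is a thick pair, and Proposition~\ref{prop:truncation}(ii) gives
$|e(z)|\le C$. By \eqref{eq:domination} and Fatou's lemma,
$$
\limsup_{\delta\to0}\ \limsup_{N\to\infty}\int|e|\,d\mu^{m+N}\le C .
$$

The integral of $q_N(\gamma(f,z))$ is within $C$ of $\Psi_q(f)$. Put
$\varphi_{\delta,N}=\G_{m+N}(q_{\delta,N})$. Homogenization changes all
these quasimorphisms by at most $C$, so
\begin{equation}\label{eq:comparison}
\limsup_{\delta\to0}\ \limsup_{N\to\infty}
|\varphi_{\delta,N}(f)-\G_n(q)(f)|\le C .
\end{equation}

\emph{Passing to the limit.}
By \eqref{eq:domination}, the sequence
$N\mapsto\varphi_{\delta,N}(f)$ is bounded. Let $\varphi_\delta(f)$ be
its limit along a fixed nonprincipal ultrafilter. Then $\varphi_\delta$
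is a homogeneous quasimorphism on $\Diff_c(\D,\mu)$ of defect at most
$C$. Apply \eqref{eq:comparison} to $f^k$, divide by $k$, and let
$k\to\infty$. This proves~(iii).

Let $f$ be supported in a disc $U$ with $\mu(U)<\delta$. Let $E$ be the
set of configurations in which at most $\delta N$ of the last $N$
points lie in $U$. By \eqref{eq:vanishing} and Lemma~\ref{lem:local},
the integral of $q_{\delta,N}(\gamma(f^k,z))$ over $E$ is bounded
independently of $k$. On the complement of $E$, the integrand has
absolute value at most $kC(f)$. Hence
$$
|\varphi_{\delta,N}(f)|\le C(f)\bigl(1-\mu^{m+N}(E)\bigr).
$$
The right-hand side tends to zero by the law of large numbers, which
proves~(ii). Proposition~\ref{prop:EPP} now extends $\varphi_\delta$
continuously to $\Homeo_c(\D,\mu)$ without increasing its defect. This
gives~(i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
By Lemma~\ref{lem:primitive}, we may assume that $q$ is primitive. If
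$n=2$, then $\G_2(q)$ is a multiple of the Calabi homomorphism, which
extends to a homomorphism $\Homeo_c(\D,\mu)\to\R$ by \cite{CHMSS2}.

Let $n\ge3$. We pass from approximations to an extension in the same
way as \cite{CHMSS2}. Choose a linear functional $\Lambda$ on the space
of all real sequences that agrees with a nonprincipal ultralimit on
bounded sequences. Put
$$
\Phi(f)=\Lambda\bigl((\varphi_{1/j}(f))_{j\ge4}\bigr),
\qquad f\in\Homeo_c(\D,\mu).
$$
This function is homogeneous by linearity. By
Theorem~\ref{thm:approximation}(i), the sequence
$\varphi_{1/j}(fg)-\varphi_{1/j}(f)-\varphi_{1/j}(g)$ is bounded by
$C$, so $D(\Phi)\le C$. By Theorem~\ref{thm:approximation}(iii), the
restriction of $\Phi$ to $\Diff_c(\D,\mu)$ is $\G_n(q)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twists}]
The quotient of the braid group $B_3$ by its center is
$\operatorname{PSL}_2(\Z)$, whose space of homogeneous quasimorphisms
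is infinite dimensional \cite{EpsteinFujiwara}. Choose a nonzero one
that vanishes on the image of an Artin generator, and let
$q\in\Q(P_3)$ be its pullback. Then $q$ is primitive and $\kappa=0$.
Ishida's theorem \cite{Ishida} says that the Gambaudo--Ghys map is
injective on $\Q(B_n)$, so $\G_3(q)\ne0$. Let $\varphi_\delta$ be the
quasimorphisms constructed above.

We first show that every $\varphi_\delta$ vanishes on radial twists.
Since $\kappa=0$, we have $q_{\delta,N}=\psi_\delta$. A Dehn twist
$T_\Delta$ fixes a ray if $\Delta$ misses a point of $X$, and it fixes
a spine otherwise. In either case it has bounded orbits in $\A$, so
$\psi_\delta(T_\Delta)=0$.

Let $f$ be a smooth radial twist and let $z$ be a generic
configuration. Up to left and right multiplication by elements of a
finite set, the braids $\gamma(f^k,z)$ lie in the abelian group
generated by the twists about concentric circles. Hence
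$\psi_\delta(\gamma(f^k,z))$ is bounded in $k$. Dominated convergence
gives $\varphi_{\delta,N}(f)=0$, and so $\varphi_\delta(f)=0$. Every
radial twist is a uniform limit of smooth ones, so $\varphi_\delta$
vanishes on all of them.

The defects are uniformly bounded. It follows that
\begin{equation}\label{eq:normal}
\sup_\delta|\varphi_\delta(f)|<\infty
\end{equation}
for every $f$ in the normal closure of the radial twists.

We violate \eqref{eq:normal} by an infinite composition, as in
\cite{LeRoux}. Start with $W_0=\D$. Given a round disc $W_{k-1}$,
choose a round disc $U_k$ with closure in $W_{k-1}$. By
\eqref{eq:scaling} and homogeneity, there is a diffeomorphism $f_k$
supported in $U_k$ with $\G_3(q)(f_k)\ge1$. The maps $f_1,\ldots,f_k$
have disjoint supports and commute. By
Theorem~\ref{thm:approximation}(iii), there is $\delta_k<1/k$ with
$$
\varphi_{\delta_k}(f_1\cdots f_k)\ge k-1 .
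$$
Let $W_k\subset W_{k-1}\setminus\overline U_k$ be a round disc of area
less than $\delta_k$, and continue.

The product $f=f_1f_2\cdots$ converges uniformly to an element of
$\Homeo_c(\D,\mu)$. Its tail $f_{k+1}f_{k+2}\cdots$ is a limit of
diffeomorphisms supported in $W_k$, so $\varphi_{\delta_k}$ vanishes on
it. The tail commutes with $f_1\cdots f_k$. Thus
$\varphi_{\delta_k}(f)\ge k-1$ for every $k$, and $f$ does not satisfy
\eqref{eq:normal}.
\end{proof}

Lemma~\ref{lem:primitive} and the graph $\A$ both rely on the
distinguished point at infinity, and our argument does not cover closed
surfaces.

\begin{question*}
Does every Gambaudo--Ghys quasimorphism of a closed surface extend to
the identity component of its group of area-preserving homeomorphisms?
\end{question*}

\end{document}
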